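\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The kinetic limit of weakly damped stochastic 2D Euler equations with hyperviscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two-dimensional Euler equations on a rectangular torus, with a fixed additive noise, a linear friction and a hyperviscosity $(-\Delta)^s$, $s\ge8$, in the limit of vanishing dissipation. For data near a Kolmogorov flow we prove that, on the dissipative time scale, the zonal flow converges to the unique solution of the closed kinetic equation predicted by Bouchet, Nardini and Tangarife. If the noise acts only on non-zonal modes, at any scale, and $s$ is large, this equation has an attracting steady jet. The fluid stays near the jet for stretched exponential times, and its fluxes converge to those of a dual cascade: the energy goes to the largest scale and the remaining enstrophy to arbitrarily small scales.
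\end{abstract}

\noindent
{\bf MSC2020}: 60H15, 35Q31, 76F55, 76E05, 37L40.\\
{\bf Keywords}: Stochastic Euler equations, stochastic averaging, zonal jets, Reynolds stress, inviscid damping, dual cascade.

\section{Introduction}

A two-dimensional fluid that is stirred at random and weakly damped organizes itself into a few large jets or vortices. In Kraichnan's picture \cite{Kr} the injected energy moves to the largest available scale and accumulates there, while enstrophy moves to small scales. One would like an equation for the large structure alone, from which the two fluxes can be computed. The obstacle is the closure problem: the mean flow is driven by second moments of the fluctuations, these are driven by third moments, and so on.

The basic model is the Euler equation with a linear friction $\gamma$ and an additive noise. For every $\gamma>0$, Bessaih and Ferrario \cite{BF20} constructed a Markov semigroup and an invariant measure on bounded vorticities. Exponential mixing for large $\gamma$ and bounded noise is proved in \cite{BFZ}. At fixed $\gamma$ the friction removes all the enstrophy, even in the limit of vanishing viscosity \cite{BF14}. Cascades can therefore be expected only when the friction vanishes too; see Kupiainen \cite{Ku} for the open problems. We study this limit after adding a hyperviscous term, as is customary in simulations (see the discussion in \cite{BCPW}). For the vorticity $\xi$ the equation is
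\begin{equation}\label{orig}
d\xi+u\cdot\nabla\xi\,dt+\gamma\xi\,dt+\nu(-\Delta)^s\xi\,dt=dW,\qquad u=\nabla^\perp\Delta^{-1}\xi .
\end{equation}
The noise $W$ is fixed, $\gamma=\alpha\nu$ with a fixed $\alpha\ge0$, and $\nu\to0$. Replacing $\xi(t)$ by $\nu^{1/2}\xi(t/\nu)$ and $W(t)$ by $\nu^{1/2}W(t/\nu)$ gives
\begin{equation}\label{eq}
d\xi+\epsilon^{-1}u\cdot\nabla\xi\,dt+A\xi\,dt=dW,\qquad A=\alpha+(-\Delta)^s,\quad \epsilon=\nu^{3/2}.
\end{equation}

This is Kuksin's scaling. The invariant measures of \eqref{eq} accumulate at invariant measures of the Euler equation \cite{Kuk,KS,Fe}, but no equation for the limit dynamics has been established. Glatt-Holtz, \v Sver\'ak and Vicol \cite{GSV} suggested that the fast Euler flow might carry enstrophy to infinite frequency and leave steady states behind. The limit has been analyzed for passive scalars \cite{BCG}, for the KdV equation \cite{KP}, and for Galerkin truncations with an additional random stirring \cite{SW}. The flux laws of the dual cascade have been derived in \cite{BCPW} from hypotheses on the solutions.

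For jets there is a precise prediction. Write the velocity as a zonal flow $(U(y),0)$ plus a fluctuation. Bouchet, Nardini and Tangarife \cite{BNT} argued by formal stochastic averaging that $U$ should obey the \emph{kinetic equation}
\begin{equation}\label{kin}
dU+AU\,dt=-\partial_y\cR(U)\,dt+dW_0 .
\end{equation}
Here $W_0$ is the zonal part of the noise, and $\cR(U)$ is the stationary Reynolds stress of the forced Euler equation linearized at the frozen profile $U$. The equation is an adiabatic form of the quasi-linear closures used for planetary jets \cite{FI}. The linearized equation has no dissipation in the limit, so even the finiteness of $\cR$ rests on inviscid damping and on the depletion of vorticity at the critical points of $U$ \cite{BM}.

We prove this prediction for every integer $s\ge8$ and for profiles in an open cone around the gravest mode of a rectangular torus. The stress $\cR$ is well defined and locally Lipschitz there, and the solution of \eqref{eq} converges in probability to the solution of \eqref{kin} (Theorem \ref{th-main}). To our knowledge this is the first rigorous derivation of the kinetic equation from the nonlinear fluid equations.

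We then solve the kinetic equation when the zonal flow is not forced at all and $s$ is large. A small seed grows, fed only by the inverse transfer of energy, and converges to a steady jet. The fluid stays near this jet up to times $\exp(\nu^{-1/(4s)})$ (Theorem \ref{th-jet}). Let $\eta_0$ and $\eta_1$ be the injection rates of energy and enstrophy. Up to an error $O(4^{-s})$, the limiting energy flux is $-\eta_0$ at all wavenumbers between the gravest mode and the forcing, and the limiting enstrophy flux is $\eta_1-\eta_0$ at all wavenumbers beyond the forcing (Corollary \ref{cor-flux}).

These results have limits. Ordinary viscosity ($s=1$), pure friction ($\nu=0$) and the square torus are not covered. The solutions start near a shear flow and are followed for very long but finite times; we do not prove that the invariant measure itself concentrates on the jet.

The main work is on the linearized equation. Its decay near the Kolmogorov flow has been studied in depth \cite{BW,LX,WZ,WZZ,BCJ,CJWZ}. We need bounds that are uniform in the profile, the zonal wavenumber and the hyperviscosity, and we obtain them from one Lyapunov function. It combines the energy--enstrophy form used in \cite{BW,LX} with a bounded version of the cross term of hypocoercivity \cite{BW,WZ}. This term acts as a conjugate operator, as in \cite{GNRS}, and gives a smoothing estimate in the sense of Kato \cite{Ka}. The Lipschitz bound on $\cR$ uses an infinitesimal form of the familiar change of variables that straightens a shear flow. The averaging step follows Khasminskii's time discretization \cite{Kh}.

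Section 2 fixes the setting. The Lyapunov function is built in Section 3, and $\cR$ is studied in Section 4. In Section 5 we prove the convergence to the kinetic equation. Section 6 deals with the jet and the fluxes.

\section{Preliminaries and assumptions}

\subsection{Mathematical setting}

Fix $\kappa>1$. The domain is the torus with period $2\pi/\kappa$ in $x$ and $2\pi$ in $y$, with normalized Lebesgue measure. The wave vectors are $p=(k,n)\in(\kappa\mathbb Z\times\mathbb Z)\setminus\{0\}$. For a function $f=\sum f_pe^{i(kx+ny)}$ of zero mean we put $\|f\|_m^2=\sum|p|^{2m}|f_p|^2$. The norm and scalar product of $L^2$ are $\|\cdot\|$ and $(\cdot,\cdot)$. The Fourier coefficients of a function of $y$ alone are written $\hat f_n$. The modes with $k=0$ are called zonal. All other modes have $|k|\ge\kappa>1$.

For each pair $\pm p$, let $e_p$ and $e_{-p}$ be the functions $\sqrt2\cos(kx+ny)$ and $\sqrt2\sin(kx+ny)$. We assume that
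\begin{equation}\label{noise}
W=\sum_p c_p\beta_pe_p,\qquad c_p=c_{-p}\ge0,\qquad c_p=0\ \text{ for all but finitely many }p,
\end{equation}
where the $\beta_p$ are independent standard Wiener processes. The rates at which energy and enstrophy enter the non-zonal modes are
\[
\eta_0=\frac12\sum_{k\ne0}c_p^2|p|^{-2},\qquad \eta_1=\frac12\sum_{k\neq0}c_p^2 .
\]
Throughout, $s\ge8$ is an integer. The eigenvalues of $A$ are $d_p=\alpha+|p|^{2s}$, and $d_n=d_{(0,n)}$.

\subsection{Zonal flows and Reynolds stress}

Let $\mathsf P_0$ be the average in $x$. We write $u=(U(y),0)+w$ with $\mathsf P_0w=0$. Then $\xi=-U'+\omega$, where $w=\nabla^\perp\psi=(-\partial_y\psi,\partial_x\psi)$ and $\Delta\psi=\omega$. The Reynolds stress $R(\omega)$ is $\mathsf P_0(w_1w_2)$ minus its mean. It satisfies $\mathsf P_0(w_2\omega)=-\partial_yR(\omega)$, so \eqref{eq} becomes
\begin{equation}\label{sys}
\begin{cases}
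dU+AU\,dt=-\epsilon^{-1}\partial_yR(\omega)\,dt+dW_0,\\
d\omega+A\omega\,dt=\epsilon^{-1}\big(L_U\omega-B(\omega)\big)dt+dW_1 .
\end{cases}
\end{equation}
Here $W_0=-\partial_y^{-1}\mathsf P_0W$, $W_1=(1-\mathsf P_0)W$, $B(\omega)=(1-\mathsf P_0)(w\cdot\nabla\omega)$, and
\[
L_U\omega=-U\partial_x\omega+U''\partial_x\Delta^{-1}\omega .
\]
The stress is controlled by the weak norm
\[
\cD(\omega)=\sum_{k\ne0}|k|\,|p|^{-3}|\omega_p|^2\ge\|\omega\|_{-3/2}^2 .
\]

\begin{lemma}\label{lem-R}
For every integer $b\ne0$,
\[
|\hat R_b(\omega)|\le C|b|^{1/2}\cD(\omega),\qquad \|R(\omega)\|_{-2}\le C\cD(\omega),\qquad \|R(\omega)\|\le C\|\omega\|^2 .
\]
\end{lemma}

\begin{proof}
With $p=(k,n)$ and $q=(k,n-b)$ we have $|\hat R_b|\le\sum_p|k|\,|p|^{-1}|q|^{-2}|\omega_p||\omega_q|$. Since $|p|\le2|b||q|$, the Cauchy--Schwarz inequality gives the first bound, and the second follows from it. The third holds because $H^1\subset L^4$.
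\end{proof}

Let $\pi U$ be the part of $U$ with $n=\pm1$; it is a Kolmogorov flow. Put $U^\perp=U-\pi U$ and $a=a(U)=\|\pi U\|$. We work in the cone
\[
\cO=\{U\in H^9:\ \|U^\perp\|_9<\delta a\},
\]
where $\delta>0$ depends only on $\kappa$ and is fixed in Proposition \ref{pr-lyap}. We take it so small that each $U\in\cO$ has exactly two critical points, both nondegenerate. A set
\[
\cK=\{U:\ a_-\le a\le a_+,\ \|U^\perp\|_9\le\delta'a\},\qquad 0<a_-<a_+,\quad 0<\delta'<\delta,
\]
is called \emph{admissible}. It is compact in $H^3$.

\subsection{Existence and uniqueness results}

For a smooth initial datum, equation \eqref{eq} has a unique global adapted solution, with paths in $C([0,\infty);H^m)$ for every $m$. This is standard: one subtracts the solution of the linear equation and uses the enstrophy estimate and parabolic regularity; see \cite[Chapter 2]{KS} and \cite{Fe}. All initial data for \eqref{eq} will be smooth and deterministic, so It\^o's formula applies without further comment.

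\section{The linearized equation}

We use the same letter for a quadratic form and for the associated symmetric bilinear form.

\begin{proposition}\label{pr-lyap}
There are $\delta,c,C>0$, depending only on $\kappa$, and quadratic forms $\cE^\pm_U$ on non-zonal fields, depending continuously on $U\in\cO$, such that
\begin{gather}
c\|\omega\|^2\le\cE_U^\pm(\omega)\le C\|\omega\|^2,\qquad |\cE_U^\pm(\omega,\tilde\omega)|\le C\|\omega\|_{-3/2}\|\tilde\omega\|_{3/2},\label{E1}\\
\pm\cE^\pm_U(\omega,L_U\omega)\le-c\,a\,\cD(\omega),\label{E2}\\
\cE_U^+(\omega,A\omega)\ge c\|\omega\|_s^2-C_s\cD(\omega).\label{E3}
\end{gather}
The constant $C_s$ depends also on $s$ and $\alpha$.
\end{proposition}

\begin{proof}
Fix $k>0$. For real $z$ put
\[
\jb z=(k^2+z^2)^{1/2},\qquad m_z=1-\jb z^{-2}\ge1-\kappa^{-2},\qquad g(z)=\frac{z}{(10^4k^2+z^2)^{1/2}} .
\]
Then $|g|\le1$, $0<g'(z)\le Ck^2\jb z^{-3}$ and $|g'''(z)|\le C\jb z^{-3}$. All constants below are independent of $k$. With $\phi_n=m_n\omega_{(k,n)}$, define the real number
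\[
J_k=\sum_n\sum_{0<|l|\le k}il\,\hat U_l\,g(n+\tfrac l2)\,\phi_n\bar\phi_{n+l}.
\]
A dot denotes the derivative along $\dot\omega=L_U\omega$.

{\bf Step 1}. In Fourier variables the equation reads
\[
\dot\phi_q=-ik\sum_j\hat U_j\,\mu(q-j,j)\,\phi_{q-j},\qquad \mu(n,j)=\frac{m_{n+j}}{m_n}\Big(1-\frac{j^2}{\jb n^2}\Big).
\]
Let $h_q=m_q\big(g(q+\frac12)-g(q-\frac12)\big)>0$ and
\[
P_k=\sum_qh_q\Big|\sum_{0<|l|\le k}il\,\hat U_l\,\phi_{q-l}\Big|^2\ge0 .
\]
We differentiate $J_k$, and we expand $P_k$ and symmetrize it in its two indices. With $n'=n+j+l$ and $z=(n+n')/2$ this gives
\begin{equation}\label{Jdot}
k^{-1}\dot J_k+P_k=\sum_n\sum_{j\ne0}\sum_{0<|l|\le k}l\,\hat U_l\hat U_j\,K(n,j,l)\,\phi_n\bar\phi_{n'},
\end{equation}
where
\[
K=g(z+\tfrac j2)\mu(n,j)-g(z-\tfrac j2)\mu(n',-j)-1_{\{|j|\le k\}}\tfrac j2\,(h_{n+j}+h_{n+l}).
\]

{\bf Step 2}. We claim that
\begin{equation}\label{Kbound}
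|K(n,j,l)|\le Cj^4l^2\jb n^{-3/2}\jb{n'}^{-3/2}.
\end{equation}
Suppose first that $|j|\le\max(k,\jb n/2)$. Then $\jb{z'}$ is comparable to $\jb n$ whenever $|z'-n|\le|j|+|l|+1$. Both $\mu(n,j)$ and $\mu(n',-j)$ equal $1-j^2\jb n^{-2}+O(|j|^3|l|\jb n^{-3})$. By Taylor's formula and the bound $g'\le C\jb n^{-1}$, the first two terms of $K$ add up to
\[
jg'(z)+O(|j|^3|l|\jb n^{-3}).
\]
If $|j|>k$, then $|jg'(z)|\le C|j|^3\jb n^{-3}$ and we are done. If $|j|\le k$, we note that $h_q=g'(q)+O(\jb q^{-3})$ and that $z$ is the midpoint of $n+j$ and $n+l$. Hence
\[
\tfrac12(h_{n+j}+h_{n+l})=g'(z)+O((j^2+l^2)\jb n^{-3}),
\]
and the terms $jg'(z)$ cancel.

If instead $|j|>\max(k,\jb n/2)$, then $\jb n,\jb{n'}\le4|j|$ and $|K|\le Cj^2(\jb n^{-2}+\jb{n'}^{-2})$. This again gives \eqref{Kbound}.

{\bf Step 3}. Consider the terms of \eqref{Jdot} with $|j|=|l|=1$. Since $\mu(n,\pm1)=m_{n\pm1}$, we have $K=0$ for $j=l$, and
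\[
K(n,1,-1)=-K(n,-1,1)=v_n:=m_{n+1}g_n^+-m_{n-1}g_n^-,
\]
where $g_n^\pm=\frac32g(n\pm\frac12)-\frac12g(n\pm\frac32)$. These terms therefore contribute $-a^2\sum v_n|\phi_n|^2$. We show that
\begin{equation}\label{vn}
v_n\ge c\jb n^{-3}.
\end{equation}
As $v_{-n}=v_n$, we may take $n\ge0$. The number $-2(g_n^+-g_n^-)$ is a third difference of $g$, so it equals $g'''(z_n)$ for some $z_n$ with $|z_n-n|<3/2$. Thus
\[
v_n=\frac{2n\,(g_n^++g_n^-)}{\jb{n+1}^2\jb{n-1}^2}-\frac{m_{n+1}+m_{n-1}}4\,g'''(z_n).
\]
Since $g'$ is even and decreases in $|z|$, for $n\ge1$ we have $g_n^++g_n^-\ge g(n+\frac12)+g(n-\frac12)\ge g(n)$. With $t=z/(100k)$,
\[
g'''(z)=(100k)^{-3}(12t^2-3)(1+t^2)^{-7/2}.
\]
If $n\le25k$, then $|t|\le1/3$ at $z_n$, so $g'''(z_n)\le-(100k)^{-3}$ and \eqref{vn} follows. If $n>25k$, we use $t^4(1+t^2)^{-3}\le4/27$, which gives $g'''(z)\le\frac{16}9g(z)z^{-3}$ for $z>0$. The first term in $v_n$ is then at least $1.9\,g(n)n^{-3}$, and the subtracted term is at most $1.1\,g(n)n^{-3}$. Since $g(n)\ge1/5$, \eqref{vn} follows again.

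{\bf Step 4}. Let $J=\sum_{k>0}J_k$. By \eqref{Kbound}, the remaining terms of \eqref{Jdot} are bounded by $C\delta a^2\sum\jb n^{-3}|\phi_n|^2$. Hence $\dot J\le-ca^2\cD$ when $\delta$ is small.

Next let $Q(\omega)=\sum(1-|p|^{-2})|\omega_p|^2$. Integration by parts gives
\[
\dot Q=2(\omega+\psi,L_U\omega)=-2(U+U'',\partial_yR(\omega)).
\]
The function $\pi U$ does not contribute to $U+U''$, so $|\dot Q|\le C\delta a\cD$ by Lemma \ref{lem-R}. We define
\[
\cE_U^\pm=Q\pm\vartheta a^{-1}J .
\]
For $|l|\le k$ the numbers $\jb n$ and $\jb{n+l}$ differ at most by a factor $2$. Since $\sum|l||\hat U_l|\le Ca$, \eqref{E1} holds for small $\vartheta$.

For \eqref{E3} we use $d_{(k,n)}\le(1+|l|/\jb{n+l})^{2s}d_{(k,n+l)}$. Choose $N_s$ so large that
\[
\sum_l|l||\hat U_l|\min(2,1+|l|/N_s)^s\le Ca\qquad\text{for all }U\in\cO,
\]
with $C$ independent of $s$. Separating the modes below and above $N_s$, we get $|J(\omega,A\omega)|\le Ca(A\omega,\omega)+C_sa\cD$. So \eqref{E3} holds for a small $\vartheta$ independent of $s$. Having fixed $\vartheta$, we take $\delta$ small enough for \eqref{E2}.
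\end{proof}

From now on $\cK$ is an admissible set. Constants may depend on $\cK$, $\kappa$, $\alpha$ and the noise. They may depend on $s$ only in statements about $\epsilon>0$. For $U\in\cK$ and small $\epsilon\ge0$, \eqref{E2} and \eqref{E3} give
\begin{equation}\label{diss}
\cE_U^+\big(\omega,(L_U-\epsilon A)\omega\big)\le-c\,\cG(\omega),\qquad \cG(\omega):=\cD(\omega)+\epsilon\|\omega\|_s^2 .
\end{equation}
Let $S^\epsilon_U(\tau)=e^{\tau(L_U-\epsilon A)}$.

\begin{corollary}\label{cor-kato}
For $U\in\cK$ and small $\epsilon\ge0$,
\begin{equation}\label{kato}
\sup_{\tau\ge0}\|S_U^\epsilon(\tau)\omega\|^2+\int_0^\infty\cD(S^\epsilon_U(\tau)\omega)\,d\tau\le C\|\omega\|^2 .
\end{equation}
For $\epsilon=0$ the same bound holds for negative times. Moreover, the solution of $\dot\omega=L_U\omega+f$, $\omega(0)=0$, satisfies
\begin{equation}\label{inhom}
\int_0^\infty\cD(\omega)\,d\tau\le C\int_0^\infty\|f\|_{3/2}^2\,d\tau .
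\end{equation}
\end{corollary}

\begin{proof}
Integrate \eqref{diss}; for negative times use $\cE_U^-$. With a source term we have $\frac d{d\tau}\cE_U^+\le-c\cD+C\cD^{1/2}\|f\|_{3/2}$ by \eqref{E1}, and \eqref{inhom} follows.
\end{proof}

\section{The averaged Reynolds stress}

For $U\in\cK$ and small $\epsilon\ge0$ we define
\[
\cR^\epsilon(U)=\sum_{k\ne0}c_p^2\int_0^\infty R\big(S^\epsilon_U(\tau)e_p\big)\,d\tau,\qquad \cR=\cR^0 .
\]
By Lemma \ref{lem-R} and \eqref{kato}, the integrals converge absolutely in $H^{-2}$, and
\begin{equation}\label{Rbound}
|\hat\cR^\epsilon_b(U)|\le C|b|^{1/2},\qquad \|\cR^\epsilon(U)\|_{-2}\le C .
\end{equation}
Since $c_p=c_{-p}$, the map $\cR$ commutes with translations in $y$. By the symmetry $(x,y)\mapsto(-x,-y)$, it sends $-U(-\,\cdot)$ to $\cR(U)(-\,\cdot)$.

The first property of $\cR$ is that the zonal flow receives all the energy injected into the fluctuation.

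\begin{lemma}\label{lem-energy}
For every $U\in\cO$ we have $(U',\cR(U))=\eta_0$.
\end{lemma}

\begin{proof}
Along $S_U^0(\tau)e_p$ we have $\frac12\frac d{d\tau}\|w\|^2=-(U',R(\omega))$, and $\|w(0)\|^2=|p|^{-2}$. By \eqref{kato} and interpolation, $\|w\|=\|\omega\|_{-1}$ tends to zero along a sequence of times. Integrate in $\tau$ and sum over $p$.
\end{proof}

Only finitely many $k$ enter $\cR^\epsilon$. In the next two proofs we fix one of them, $k>0$, and identify a field $2\operatorname{Re}(\omega(y)e^{ikx})$ with the complex function $\omega(y)$. We use the usual Sobolev norms on the circle, so that $\cD(\omega)$ is equivalent to $\|\omega\|_{-3/2}^2$. Then
\[
L_U=-ikM_U,\qquad M_U=U-U''G,\qquad G=(\partial_y^2-k^2)^{-1}.
\]
We write $f$ for the smooth function that represents $e_p$.

\begin{proposition}\label{pr-visc}
As $\epsilon\to0$, $\cR^\epsilon\to\cR$ in $H^{-2}$, uniformly on $\cK$. The limit $\cR:\cK\to H^{-2}$ is continuous for the topology of $H^3$.
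\end{proposition}

\begin{proof}
Since $\cK$ is compact in $H^3$, both claims follow if $\cR^\epsilon(U_\epsilon)\to\cR(U)$ whenever $U_\epsilon\in\cK$ and $U_\epsilon\to U$ in $H^3$. Let $\omega^\epsilon(\tau)=S_{U_\epsilon}^\epsilon(\tau)f$. We have $L_{U_\epsilon}\to L_U$ in operator norm and $e^{-\epsilon\tau A}\to1$ strongly. By the Dyson series, $\omega^\epsilon(\tau)\to S^0_U(\tau)f$ in $L^2$, uniformly on bounded intervals. In view of Lemma \ref{lem-R}, it remains to prove that
\begin{equation}\label{tail}
\lim_{T\to\infty}\limsup_{\epsilon\to0}\int_T^\infty\|\omega^\epsilon\|_{-3/2}^2\,d\tau=0 .
\end{equation}

{\bf Step 1}. We show that $e^{ikU\tau}S^0_U(\tau)f$ has a limit $f_\infty$ in $L^2$ as $\tau\to\infty$. The group $S_U^0$ is uniformly bounded. By a theorem of Sz.-Nagy \cite{SN} it is similar to a unitary group, so $kM_U=\Lambda^{-1}H\Lambda$ with $H$ self-adjoint. By Corollary \ref{cor-kato}, the function $\tau\mapsto(S_U^0(\tau)f_1,f_2)$ belongs to $L^2(\mathbb R)$ for all $f_1\in L^2$ and all smooth $f_2$. Hence $H$ has purely absolutely continuous spectrum.

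Pearson's theorem \cite[Theorem XI.7]{RS} states the following. If $H_1$ and $H$ are self-adjoint, $I$ is bounded and $H_1I-IH$ is of trace class, then $e^{i\tau H_1}Ie^{-i\tau H}$ converges strongly on the absolutely continuous subspace of $H$. We apply it with $H_1=kU$ and $I=\Lambda^{-1}$. The operator $H_1I-IH=kU''G\Lambda^{-1}$ is of trace class because $G$ is. This proves the claim.

{\bf Step 2}. We construct an approximate solution for large times. Let $\varphi$ be smooth and vanish near the critical points of $U$. Put $\tau_\epsilon=\epsilon^{-1/(2s+1)}$ and $N=\tau_\epsilon^{1/2}$, and let $V$ be the part of $U_\epsilon$ with $|n|\le N$. Define
\[
\tilde\omega=\chi\,e^{-ikV\tau},\qquad \chi=\varphi\exp\Big(-\frac{\epsilon\,\tau^{2s+1}(kV')^{2s}}{2s+1}\Big).
\]
For small $\epsilon$, $|V'|\ge c$ on the support of $\varphi$. Therefore
\[
\|\partial_y^j\chi\|_{L^\infty}\le C_jN^je^{-c(\tau/\tau_\epsilon)^{2s+1}},
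\]
and the factor $N^j$ can be omitted for $j\le2$. The constants in this step depend on $\varphi$. Two integrations by parts give $\|\tilde\omega\|_{-2}\le C\tau^{-2}$, and so $\|\tilde\omega\|_{-3/2}\le C\tau^{-3/2}$. Moreover
\[
(\partial_\tau-L_{U_\epsilon}+\epsilon A)\tilde\omega=ik(U_\epsilon-V)\tilde\omega-ikU_\epsilon''G\tilde\omega+\epsilon\big(A-(k\tau V')^{2s}\big)\tilde\omega .
\]
In $L^1(T,\infty;L^2)$ the first term has norm at most $CN^{-8}\tau_\epsilon$, and the second at most $C/T$. In the third, each derivative that does not produce a factor $k\tau V'$ costs at most $N$. Its $L^2$ norm is thus at most $C\epsilon N(\tau+N)^{2s-1}e^{-c(\tau/\tau_\epsilon)^{2s+1}}$, whose integral in $\tau$ is at most $CN/\tau_\epsilon$.

We apply Duhamel's formula and \eqref{kato} to $\omega^\epsilon-\tilde\omega$ on $[T,\infty)$. This gives
\[
\limsup_{\epsilon\to0}\|\omega^\epsilon\|_{L^2(T,\infty;H^{-3/2})}\le C\|e^{ikUT}S_U^0(T)f-\varphi\|+C_\varphi T^{-1},
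\]
with $C$ independent of $\varphi$. Let $T\to\infty$ and then let $\varphi\to f_\infty$ in $L^2$. We obtain \eqref{tail}.
\end{proof}

Differentiating $S_U^0(\tau)$ with respect to $U$ costs a factor $\tau$, which \eqref{kato} cannot absorb. The following bound holds because a variation of the profile is, up to a smoothing operator, a change of coordinates.

\begin{proposition}\label{pr-lip}
If the segment joining $U$ and $\tilde U$ lies in $\cK$, then
\[
\|\cR(U)-\cR(\tilde U)\|_{-2}\le C\|U-\tilde U\|_9 .
\]
\end{proposition}

\begin{proof}
Let $\omega(\tau)=S_U^0(\tau)f$ and $\psi=G\omega$. For real $\varphi\in H^2$ of zero mean, $(R(\omega),\varphi)$ is a fixed multiple of
\[
q(\psi)=\operatorname{Im}\int\varphi\,\psi'\bar\psi\,dy .
\]
Multiplication by a function in $H^1$ is bounded on $H^{1/2}$, so
\begin{equation}\label{qb}
\Big|\int\chi\,\psi_1'\bar\psi_2\,dy\Big|\le C\|\chi\|_1\|\psi_1\|_{1/2}\|\psi_2\|_{1/2}.
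\end{equation}
The function $I_T(U)=\int_0^T(1-\tau/T)\,q(\psi(\tau))\,d\tau$ is smooth in $U$ and tends to $\int_0^\infty q\,d\tau$ as $T\to\infty$. It suffices to bound its derivative in a direction $V$ with $\|V\|_9=1$ by $C\|\varphi\|_2$, uniformly in $T$.

{\bf Step 1}. Choose constants $\sigma_0,\sigma_1$ such that $V-\sigma_1U-\sigma_0$ vanishes at the two critical points of $U$. These points are nondegenerate, so Hardy's inequality gives
\[
V=\zeta U'+\sigma_1U+\sigma_0,\qquad \|\zeta\|_7+|\sigma_0|+|\sigma_1|\le C .
\]

{\bf Step 2}. Write $\partial=\partial_y$. We use $\equiv$ for equality up to an operator from $H^{-3/2}$ to $H^{3/2}$ of norm at most $C$. From $\partial^2G=1+k^2G$ and $[\chi,G]=G(2\chi'\partial+\chi'')G$ we get
\begin{align*}
[\zeta\partial,G]&=G(2\zeta'\partial^2+\zeta''\partial)G\equiv2\zeta'G,\\
[\partial G,U]&=-U'G-2k^2GU'G+\partial GU''G\equiv-U'G .
\end{align*}
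Also $[\zeta''\partial G,U''G]\equiv0$, since both products gain three derivatives. Hence the operator $Z=\zeta\partial+\zeta''\partial G$ satisfies
\[
[Z,M_U]\equiv\zeta U'-(\zeta U'''+2\zeta'U''+\zeta''U')G=M_{\zeta U'} .
\]
It follows that $L_V=[Z,L_U]+\sigma_1L_U-ik\sigma_0+P$ with $P\equiv0$.

{\bf Step 3}. By Duhamel's formula, the derivative of $\omega(\tau)$ in the direction $V$ is
\[
Z\omega(\tau)-S_U^0(\tau)Zf+\int_0^\tau S_U^0(\tau-\tau')P\omega(\tau')\,d\tau'+\sigma_1\tau\,\partial_\tau\omega(\tau)-ik\sigma_0\tau\,\omega(\tau).
\]
We bound the contribution of each term to the derivative of $I_T$.

For the first term, $GZ\omega=\zeta\psi'+\tilde\psi$ with $\|\tilde\psi\|_{1/2}\le C\|\omega\|_{-3/2}$. After an integration by parts, the derivative of $q$ in the direction $\zeta\psi'$ equals $-\operatorname{Im}\int\zeta\varphi'\psi'\bar\psi\,dy$. So \eqref{qb} and \eqref{kato} apply.

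The second and third terms are bounded in $L^2(0,\infty;H^{-3/2})$ by \eqref{kato} and \eqref{inhom}, and \eqref{qb} applies again.

The fourth term contributes
\[
\sigma_1\int_0^T(1-\tau/T)\,\tau\,\partial_\tau q\,d\tau=-\sigma_1\int_0^T(1-2\tau/T)\,q\,d\tau,
\]
which is bounded. The last term rotates the phase of $\psi$ and does not change $q$.
\end{proof}

\section{The kinetic equation}

A solution of \eqref{kin} is a continuous process with values in $\cO$ for which the residual
\[
\operatorname{Res}[U](t)=U(t)-e^{-tA}U(0)+\int_0^te^{-(t-t')A}\partial_y\cR(U(t'))\,dt'-\int_0^te^{-(t-t')A}dW_0(t')
\]
vanishes. Since $s\ge8$,
\begin{equation}\label{smooth}
\|e^{-tA}\partial_y\|_{H^{-2}\to H^9}\le Ct^{-3/4}e^{-t/2}.
\end{equation}
By Proposition \ref{pr-lip} and the contraction principle, each datum in $\cO$ has a unique solution, which exists until it has left every admissible set. We can now state the main result.

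\begin{theorem}\label{th-main}
Let $s\ge8$ and $\alpha\ge0$, and assume \eqref{noise}. Let $U^0$ be a solution of \eqref{kin} with a deterministic datum in an admissible set $\cK$, and let $\theta^0$ be its exit time from $\cK$. Let $(U^\epsilon,\omega^\epsilon)$ be solutions of \eqref{sys} with
\[
U^\epsilon(0)\to U^0(0)\ \text{ in }H^9,\qquad\|\omega^\epsilon(0)\|^2\le\epsilon .
\]
Then, for every $T>0$,
\[
\sup_{t\le T\wedge\theta^0}\big(\|U^\epsilon(t)-U^0(t)\|_9+\|\omega^\epsilon(t)\|\big)\longrightarrow0\qquad\text{in probability as }\epsilon\to0 .
\]
\end{theorem}

\begin{proof}
Choose $\rho>0$ and an admissible set $\cK'$ that contains all balls of radius $\rho$ in $H^9$ with center in $\cK$. We use Proposition \ref{pr-res} below for $\cK'$. It provides an event, of probability tending to one, on which $\|\omega^\epsilon\|$ tends to zero uniformly and $\|\operatorname{Res}[U^\epsilon]\|_9\le r_\epsilon\to0$, until $U^\epsilon$ leaves $\cK'$.

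Put $X(t)=\|U^\epsilon(t)-U^0(t)\|_9$. On this event, as long as $t\le T\wedge\theta^0$ and $X\le\rho$, Proposition \ref{pr-lip} and \eqref{smooth} give
\[
X(t)\le X(0)+r_\epsilon+C\int_0^t(t-t')^{-3/4}X(t')\,dt' .
\]
Iterating this inequality, we get $X(t)\le C_T(X(0)+r_\epsilon)$. For small $\epsilon$ this is less than $\rho$. By continuity, the bound therefore holds up to $T\wedge\theta^0$.
\end{proof}

\subsection{Estimates in probability}

We now prove the estimate used above. It holds for much longer times than were needed there. Put
\[
\lambda=\epsilon^{-1/(2s)}=\nu^{-3/(4s)} .
\]

\begin{proposition}\label{pr-res}
Let $s\ge8$, assume \eqref{noise}, and let $\cK$ be admissible. There are $c>0$ and numbers $r_\epsilon\to0$ with the following property for small $\epsilon$. Let $(U,\omega)$ solve \eqref{sys} with $U(0)\in\cK$ and $\|\omega(0)\|^2\le\epsilon$, and let $\theta$ be the exit time of $U$ from $\cK$. Then, with probability at least $1-e^{-c\sqrt\lambda}$,
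\[
\|\omega(t)\|^2\le\epsilon\lambda^4\quad\text{and}\quad\|\operatorname{Res}[U](t)\|_9\le r_\epsilon\qquad\text{for all }t\le\theta\wedge e^{\lambda^{1/3}} .
\]
\end{proposition}

\begin{proof}
In Steps 1--4 we use the fast time $\tau=t/\epsilon$, in which the noises are $\sqrt\epsilon\,W_0$ and $\sqrt\epsilon\,W_1$ with $W$ as in \eqref{noise}. We stop at the first time $\tau^*$ at which $t=\theta\wedge e^{\lambda^{1/3}}$ or $\|\omega\|^2=\epsilon\lambda^4$. All estimates refer to $\tau\le\tau^*$.

Cut the time axis into windows $I_j=[\tau_j,\tau_{j+1}]$, where $\tau_j=j\ell$ and $\ell=\lambda^5$. In the slow time a window has length $h=\epsilon\ell=\lambda^{5-2s}$. On $I_j$ we freeze the profile at $U_j=U(\tau_j)$ and write
\begin{equation}\label{frozen}
d\omega=(L_{U_j}-\epsilon A)\omega\,d\tau+F\,d\tau+\sqrt\epsilon\,dW_1,\qquad F=L_{U-U_j}\omega-B(\omega).
\end{equation}
Let $\cE_j=\cE^+_{U_j}$. For $0<|b|\le\lambda$ let
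\[
\Sigma_{j,b}(\omega)=\int_0^\infty\hat R_b\big(S^\epsilon_{U_j}(\tau)\omega\big)\,d\tau .
\]
By Lemma \ref{lem-R} and \eqref{kato}, this quadratic form is bounded on $L^2$ with norm at most $C|b|^{1/2}$.

{\bf Step 1}. Let $\mathcal M$ be a continuous martingale whose quadratic variation grows at rate at most $C\sigma^2$. We apply the exponential martingale inequality on every interval with integer endpoints in $[0,\epsilon^{-1}e^{\lambda^{1/3}}+1]$. Outside an event of probability at most $C\epsilon^{-2}e^{2\lambda^{1/3}}e^{-c\sqrt\lambda}$ we obtain
\begin{equation}\label{mart}
|\mathcal M(\tau)-\mathcal M(\tau')|\le\sigma\lambda^{1/4}(1+|\tau-\tau'|)^{1/2}\qquad\text{for all }\tau,\tau' .
\end{equation}
We use this with $\sigma=\sqrt\epsilon$ for the components of $\sqrt\epsilon\,W_0$. We use it with $\sigma=\epsilon\lambda^2$ for the stopped martingales
\[
2\sqrt\epsilon\int\cE_j(\omega,dW_1),\qquad 2\sqrt\epsilon\,|b|^{-1/2}\int\Sigma_{j,b}(\omega,dW_1),
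\]
where $j$ is the index of the current window. There are $O(\lambda)$ martingales in all. Hence \eqref{mart} holds for all of them with probability at least $1-e^{-c\sqrt\lambda}$, for a smaller $c$. The rest of the argument is pathwise on this event.

{\bf Step 2}. The profile moves little in one window. For $\tau\in I_j$, the mild form of \eqref{sys} gives
\begin{equation}\label{incr}
\|U(\tau)-U_j\|_3\le Ch^{3/s}+C\lambda^4h^{1-2/s}+C\lambda^{11/4-s}\le C\lambda^{-33/8}.
\end{equation}
The first term comes from $\|(e^{-tA}-1)U_j\|_3\le Ct^{3/s}\|U_j\|_9$. The second comes from $\|e^{-tA}\partial_y\|_{L^2\to H^3}\le Ct^{-2/s}$ and $\|R(\omega)\|\le C\epsilon\lambda^4$. The third bounds the finite-dimensional stochastic convolution, by \eqref{mart} and an integration by parts. The last inequality uses $s\ge8$.

Separating the modes below and above $\lambda$, we see that
\begin{equation}\label{interp}
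\|\omega\|_m^2\le\lambda^{2m+3}\cG(\omega),\qquad 0\le m\le s .
\end{equation}
Also $\|L_V\omega\|\le C\|V\|_3\|\omega\|_1$ and $\|B(\omega)\|\le C\|\omega\|\|\omega\|_2$. Since $\|\omega\|\le\lambda^{2-s}$, it follows that
\begin{equation}\label{Fb}
\|\omega\|\|F\|\le C(\lambda^{4-33/8}+\lambda^{7-s})\,\cG\le C\lambda^{-1/8}\cG .
\end{equation}

{\bf Step 3}. We apply It\^o's formula to $\cE_j(\omega)$ and use \eqref{diss} and \eqref{Fb}. On $I_j$,
\begin{equation}\label{itoE}
d\cE_j+c\,\cG\,d\tau\le C\epsilon\,d\tau+d\mathcal M .
\end{equation}
By \eqref{interp}, $\cG\ge c\lambda^{-3}\cE_j$. We solve the inequality and bound the martingale term by \eqref{mart}, after an integration by parts. This yields
\[
\|\omega(\tau)\|^2\le Ce^{-c(\tau-\tau_j)/\lambda^3}\|\omega(\tau_j)\|^2+C\epsilon\lambda^{15/4}.
\]
Since $\ell/\lambda^3=\lambda^2$, we get $\|\omega\|^2\le C\epsilon\lambda^{15/4}$, first at the times $\tau_j$ and then on all of $[0,\tau^*]$. So the level $\epsilon\lambda^4$ is not reached, and the first claim is proved. Integrating \eqref{itoE} also gives
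\begin{equation}\label{intG}
\int_{I_j\cap[0,\tau^*]}\cG\,d\tau\le C\epsilon(\lambda^4+\ell+\lambda^{19/4})\le C\epsilon\ell .
\end{equation}

{\bf Step 4}. By its definition, $\Sigma_{j,b}$ satisfies
\[
2\Sigma_{j,b}\big(\omega,(L_{U_j}-\epsilon A)\omega\big)=-\hat R_b(\omega),\qquad\sum_{k\ne0}c_p^2\,\Sigma_{j,b}(e_p)=\hat\cR_b^\epsilon(U_j).
\]
We apply It\^o's formula to $\Sigma_{j,b}(\omega)$ along \eqref{frozen}. The boundary terms are at most $C|b|^{1/2}\epsilon\lambda^4$. The term with $F$ is bounded by \eqref{Fb} and \eqref{intG}, and the martingale by \eqref{mart}. For every complete window and $0<|b|\le\lambda$ we obtain
\begin{equation}\label{avg}
\Big|\int_{I_j}\big(\hat R_b(\omega)-\epsilon\hat\cR_b^\epsilon(U_j)\big)d\tau\Big|\le C|b|^{1/2}\epsilon\,(\lambda^4+\lambda^{-1/8}\ell+\lambda^{19/4})\le C|b|^{1/2}\lambda^{-1/8}\epsilon\ell .
\end{equation}

{\bf Step 5}. We return to the slow time. On the $j$-th window put
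\[
E_b=|b|^{-1/2}\big(\epsilon^{-1}\hat R_b(\omega)-\hat\cR_b^\epsilon(U_j)\big),
\]
and let $Y_b(t)=\int_0^te^{-d_b(t-t')}E_b(t')\,dt'$. We have three bounds.
\begin{enumerate}
\item[(a)] $|E_b|\le C\lambda^4$, by Lemma \ref{lem-R} and \eqref{Rbound}.
\item[(b)] $\int|E_b|\,dt\le Ch$ on each window, by \eqref{intG}.
\item[(c)] $|\int E_b\,dt|\le C\lambda^{-1/8}h$ on each complete window if $|b|\le\lambda$, by \eqref{avg}.
\end{enumerate}
If $d_bh\le1$, then $|b|\le\lambda$ and the exponential varies by a factor $1+O(d_bh)$ on each window. Summing over the windows, (b) and (c) give $|Y_b|\le C(\lambda^{-1/8}d_b^{-1}+h)$. If $d_bh>1$, then (b) gives $|Y_b|\le Ch$ and (a) gives $|Y_b|\le C\lambda^4d_b^{-1}$. In both cases
\[
|Y_b|\le C\lambda^{-1/8}d_b^{-1}+C\min(h,\lambda^4d_b^{-1}).
\]
The two entries of the minimum are comparable at $|b|=\lambda^{1-1/(2s)}$. Therefore
\[
\sum_b|b|^{21}|Y_b|^2\le C\lambda^{-1/4}+Ch^2\lambda^{22-11/s}\le C\lambda^{-1/4}.
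\]
This says that replacing $\epsilon^{-1}R(\omega)$ by $\cR^\epsilon(U_j)$ in the mild equation for $U$ produces an error $O(\lambda^{-1/8})$ in $H^9$.

Finally, by Proposition \ref{pr-visc} and \eqref{incr}, $\|\cR^\epsilon(U_j)-\cR(U(t))\|_{-2}$ is bounded by a deterministic quantity that tends to zero. The kernel in \eqref{smooth} is integrable on $(0,\infty)$, so the bound on the residual follows.
\end{proof}

\section{Condensation and dual cascade}

In this section no zonal mode is forced:
\begin{equation}\label{nozonal}
c_{(0,n)}=0\ \text{ for all }n,\qquad\eta_0>0 .
\end{equation}
The forced modes may lie at any scale. Equation \eqref{kin} is now deterministic. Put $a_*=(\eta_0/d_1)^{1/2}$, where $d_1=1+\alpha$. Fix any $0<a_0<a_*/2$ and $a_1>2a_*$, and let
\[
X_\rho=\{U:\ a_0\le a\le a_1,\ \|U^\perp\|_9\le\rho\}.
\]

\begin{theorem}\label{th-jet}
Assume \eqref{noise} and \eqref{nozonal}. There are $\rho,C>0$ and $s_1$, depending only on $\kappa$, $\alpha$, $a_0$, $a_1$ and the noise, such that the following holds for $s\ge s_1$.
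\\
i) Equation \eqref{kin} has a steady solution $U^*$ with
\[
(AU^*,U^*)=\eta_0,\qquad\|U^*-\sqrt2\,a_*\sin y\|_9\le C4^{-s}.
\]
Let $\dist(U)$ be the distance in $H^9$ from $U$ to the translates of $U^*$. Every solution of \eqref{kin} that starts in $X_\rho$ is global, and $\dist(U(t))\le Ce^{-t/2}\dist(U(0))$.
\\
ii) There are $c,C'>0$ and numbers $r'_\epsilon\to0$ with the following property for small $\epsilon$. If $(U^\epsilon,\omega^\epsilon)$ solves \eqref{sys} with $U^\epsilon(0)\in X_\rho$ and $\|\omega^\epsilon(0)\|^2\le\epsilon$, then with probability at least $1-e^{-c\sqrt\lambda}$
\[
\dist(U^\epsilon(t))\le C'e^{-ct}+r'_\epsilon,\qquad\|\omega^\epsilon(t)\|^2\le\epsilon\lambda^4\qquad\text{for all }t\le e^{\lambda^{1/3}} .
\]
\end{theorem}

\begin{proof}
Let $\cK=\{a_0/2\le a\le2a_1,\ \|U^\perp\|_9\le\delta a/2\}$. For small $\rho$ it contains the $\rho$-neighborhood of $X_{2\rho}$. In Steps 1 and 2 the constants do not depend on $s$ or $\rho$. We shall use that
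\begin{equation}\label{gap}
\sum_{|n|\ge2}\frac{n^{12}}{d_n-1/2}\le C4^{-s}.
\end{equation}

{\bf Step 1}. Consider a solution of \eqref{kin} while it lies in $X_{2\rho}$. By Lemma \ref{lem-energy},
\begin{equation}\label{amp}
\frac12\frac{d}{dt}a^2=\eta_0-d_1a^2-\big((U^\perp)',\cR(U)\big).
\end{equation}
By \eqref{Rbound} the last term is at most $C\rho$ in absolute value, hence at most $\eta_0/2$ for small $\rho$. So $a$ cannot leave $[a_0,a_1]$. Estimating the mild equation mode by mode with \eqref{gap}, we get
\[
\|U^\perp(t)\|_9\le e^{-t}\|U^\perp(0)\|_9+C4^{-s}.
\]
Take $s$ so large that $C4^{-s}\le\rho/2$. Then solutions starting in $X_\rho$ are global, stay in $X_{2\rho}$, and belong to $X_\rho$ for $t\ge1$.

{\bf Step 2}. We pass to the frame in which the first harmonic has a fixed phase. Thus $\tilde U(t,y)=U(t,y+y_0(t))=\sqrt2\,a\sin y+V$, with $\pi V=0$. Then
\[
\partial_t\tilde U+A\tilde U=-\partial_y\cR(\tilde U)+\dot y_0\,\partial_y\tilde U,\qquad\dot y_0=a^{-1}\big(\partial_y\cR(\tilde U),\sqrt2\cos y\big).
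\]
The profiles of this form in $X_{2\rho}$ make up a convex set. By Proposition \ref{pr-lip}, the right-hand side is Lipschitz on this set, from $H^9$ to $H^{-3}$.

Take two solutions. Let $\mathsf x$ be the absolute difference of their values of $a^2$, and let $\mathsf v$ be the $H^9$ norm of the difference of their values of $V$. From \eqref{amp}, for small $\rho$,
\[
\dot{\mathsf x}\le-2d_1\mathsf x+C\rho\,\mathsf x+C\mathsf v\le-\mathsf x+C\mathsf v .
\]
Write $|\mathsf x|_*=\sup_{t\le T}e^{t/2}\mathsf x(t)$, and likewise for $\mathsf v$. The last inequality and \eqref{gap} give
\[
|\mathsf x|_*\le\mathsf x(0)+C|\mathsf v|_*,\qquad|\mathsf v|_*\le\mathsf v(0)+C4^{-s}(|\mathsf x|_*+|\mathsf v|_*).
\]
For large $s$ we conclude that $\mathsf x(t)+\mathsf v(t)\le Ce^{-t/2}(\mathsf x(0)+\mathsf v(0))$.

By the contraction principle, the flow in this frame has a unique fixed point $U^*$ in $X_\rho$. The symmetry $U\mapsto-U(-\,\cdot)$ and uniqueness show that $U^*$ is odd. Then $\cR(U^*)$ is even and $\dot y_0=0$, so $U^*$ is a steady solution of \eqref{kin}. Lemma \ref{lem-energy} gives $(AU^*,U^*)=\eta_0$, and \eqref{Rbound} gives
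\begin{equation}\label{coef}
|\hat U^*_n|\le C|n|^{3/2}d_n^{-1}.
\end{equation}
These two facts imply the bound on $U^*-\sqrt2\,a_*\sin y$. They also imply $\|U^*\|_{10}\le C$, so that $\dist(U)$ is comparable to $\|\tilde U-U^*\|_9$. This proves i). Increasing $s_1$, we may assume that $U^*$ is an interior point of $X_\rho$.

{\bf Step 3}. We work on the event given by Proposition \ref{pr-res} for $\cK$. The residual computed from a later initial time $t_0$ is $\operatorname{Res}(t)-e^{-(t-t_0)A}\operatorname{Res}(t_0)$, so its norm is at most $2r_\epsilon$. Suppose that $U^\epsilon(t_0)\in X_\rho$. As in the proof of Theorem \ref{th-main}, on $[t_0,t_0+T]$ the profile $U^\epsilon$ stays within $C_Tr_\epsilon$ of the solution of \eqref{kin} that starts from $U^\epsilon(t_0)$. In particular it does not leave $\cK$.

By i), we can fix $T$ so large that, for small $\epsilon$, $U^\epsilon(t_0+T)\in X_\rho$ and
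\[
\dist(U^\epsilon(t_0+T))\le\tfrac12\dist(U^\epsilon(t_0))+C_Tr_\epsilon .
\]
Iterating up to the time $e^{\lambda^{1/3}}$ proves ii).
\end{proof}

We finish with the fluxes. Let $\xi_{\le N}$ be the part of $\xi$ with $|p|\le N$. The mean fluxes of energy ($i=0$) and of enstrophy ($i=1$) through the wavenumber $N$ are
\[
\Pi_i(N)=\frac1T\int_0^T\epsilon^{-1}\big(u\cdot\nabla\xi,\,(-\Delta)^{i-1}\xi_{\le N}\big)\,dt .
\]
A positive flux is directed towards small scales. These numbers coincide with the corresponding averages for the original equation \eqref{orig} over the time interval $[0,T/\nu]$.

\begin{corollary}\label{cor-flux}
In the setting of Theorem \ref{th-jet} ii), let $T=T_\epsilon\to\infty$ with $T_\epsilon\le e^{\lambda^{1/3}}$. For every $N\ge1$, $\Pi_i(N)$ converges in probability to
\[
\Pi_i^*(N)=\frac12\sum_{|p|\le N}c_p^2|p|^{2i-2}-\sum_{|n|\le N}n^{2i}d_n|\hat U^*_n|^2 .
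\]
In particular, with a constant $C$ independent of $N$ and $s$,
\begin{align*}
|\Pi_0^*(N)+\eta_0|&\le C4^{-s}&&\text{if all forced modes have }|p|>N,\\
|\Pi_1^*(N)-(\eta_1-\eta_0)|&\le C4^{-s}&&\text{if all forced modes have }|p|\le N .
\end{align*}
\end{corollary}

\begin{proof}
Apply It\^o's formula to $\frac12\|\xi_{\le N}\|_{i-1}^2$ and divide by $T$. On the event of Theorem \ref{th-jet} ii), the boundary terms are $O(1/T)$ and the dissipation in the non-zonal modes with $|p|\le N$ tends to zero. The dissipation in the zonal modes is invariant under translations, so its time average tends to its value at $U^*$. The martingale involves only $\omega$. Stopped when $\|\omega\|^2$ exceeds $\epsilon\lambda^4$ and divided by $T$, it has variance $O(\epsilon\lambda^4/T)$. This proves the convergence.

By \eqref{coef} we have $\sum_{|n|\ge2}n^2d_n|\hat U_n^*|^2\le C4^{-s}$. Together with $(AU^*,U^*)=\eta_0$, this gives the two estimates.
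\end{proof}

Since $\eta_1\ge\kappa^2\eta_0$, the enstrophy flux is bounded away from zero for large $s$, however large $N$ is. So enstrophy is dissipated anomalously in the limit $\nu\to0$, with a fixed noise.

\begin{remark}
The Krylov--Bogoliubov averages $\mu_\epsilon=T^{-1}\int_0^T\operatorname{Law}(\xi(t))\,dt$, with $T=e^{\lambda^{1/3}}$, are invariant up to an error $2t/T$ in total variation at time $t$. By Theorem \ref{th-jet} they concentrate on the translates of the jet $U^*$. To draw the same conclusion for the exact invariant measure, one would have to show that the fluid returns to the jet from an arbitrary state faster than it leaves it. This remains open.
\end{remark}

\end{document}
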